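\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\Mg{\mathfrak M}\def\Bg{\mathfrak B}\def\Ng{\mathfrak N}\def\Qg{\mathfrak Q}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cY{\mathcal Y}
\def\ASD{\mathrm{ASD}}\def\lf{\mathrm{lf}}\def\Conf{\mathrm{Conf}}\def\Sym{\mathrm{Sym}}
\def\vv{{\vee\vee}}

\begin{document}
\title[Betti numbers in arbitrary rank and charge]{Instanton moduli spaces on class VII surfaces. The Betti numbers of the compactifications by sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex surface with a global spherical shell, endowed with a Gauduchon metric for which $\deg K_X<0$. We complete the instanton moduli spaces of $X$ by torsion-free sheaves, and we compute the rational cohomology groups of the resulting stacks in every rank and charge, reductions included. The generating series of the Poincar\'e series is an explicit quotient of theta functions. The main step shows that, on a Hopf surface, the sheaves which are locally free along one circle can be concentrated homologically on a second circle.
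\end{abstract}
\maketitle

\section{Introduction}

\subsection{Instanton moduli spaces on class VII surfaces}

Let $X$ be a compact complex surface containing a global spherical shell: a primary Hopf surface, a Kato surface, or a blowup of one of these. By the recently announced solution of the global spherical shell conjecture \cite{OAI}, which we do not use, this includes all minimal class VII surfaces with $b_2>0$. One has $b_1=1$, $p_g=0$, $\mathrm{Pic}^0(X)\simeq\C^*$, and $H^2(X,\Z)$ has a basis $e_1,\dots,e_b$ with $e_ie_j=-\delta_{ij}$. Let $g$ be a Gauduchon metric with $\deg_gK_X<0$; such metrics exist \cite{Te2}. We normalize slopes so that the slope of a line bundle is its Einstein constant.

Fix $r\geq2$, put $G=\mathrm{SU}(r)$, and fix a holomorphic line bundle $\cD$ with $c_1(\cD)=\sum d_ie_i$. The \emph{charge} of a sheaf of rank $r$ is
$$\kappa=c_2-\frac{r-1}{2r}c_1^2\ .$$
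Consider the Hermitian bundle of rank $r$ and charge $\kappa$ whose determinant underlies $\cD$. Let $\cA^\ASD_\kappa$ be the space of its projectively anti-self-dual connections with fixed determinant, and $\cG$ its group of gauge transformations of determinant one. The Kobayashi--Hitchin correspondence \cite{LT} identifies $\cM_\kappa=\cA^\ASD_\kappa/\cG$ with the moduli space of polystable bundles with determinant $\cD$.

These spaces are the main tool in Teleman's program for finding curves on class VII surfaces \cite{Te1}, \cite{Te3}. Since the degree takes all real values on $\mathrm{Pic}^0(X)$, reductions cannot be avoided and semistability is not an open condition. The local effect is described in \cite{Te4}: around a circle of regular reductions, a rank 2 moduli space is a ``flip passage'', which in general is not a complex space.

Much less is known about the global topology. Teleman described the spaces with $r=2$, $\cD=K_X$, $c_2=0$ for small $b$. Braam and Hurtubise \cite{BH} described the space of charge one on the classical Hopf surface. Witten \cite{Wi} asked whether the instanton moduli spaces of $S^1\times S^3$ are connected; for $\mathrm{SU}(2)$ this is answered in \cite{Ga}, \cite{BG}.

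\subsection{Torsion-free sheaves. The problem}

On a projective surface one completes the instanton moduli spaces by torsion-free sheaves. Their Betti numbers are given by G\"ottsche's formula in rank one \cite{Go}, and on ruled surfaces by the formulae of Yoshioka and Mozgovoy \cite{Yo}, \cite{Mo}.

In our situation the semistable locus must be thickened to obtain a complex analytic object. For $\varepsilon>0$ let $\Mg^\varepsilon_\kappa$ be the stack of pairs $(E,\det E\simeq\cD)$, where $E$ is torsion-free of rank $r$ and charge $\kappa$, and all its Harder--Narasimhan slopes differ from $\mu(E)$ by less than $\varepsilon$. Let $\Bg^\varepsilon_\kappa$ be its locally free part. We will see that, for small $\varepsilon$,
\begin{itemize}
\item $\Mg^\varepsilon_\kappa$ is a smooth analytic stack of dimension $2r\kappa$, whose cohomology does not depend on $\varepsilon$;
\item $\Bg^\varepsilon_\kappa$ has the homotopy type of the homotopy quotient $\cA^\ASD_\kappa/\!/\cG$.
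\end{itemize}
We write $\Mg_\kappa$ for $\Mg^\varepsilon_\kappa$ with $\varepsilon$ small. Homology and cohomology have rational coefficients, and those of a stack are those of the nerve of an atlas \cite{No}. Poincar\'e series are denoted by $P_t$.

\medskip\noindent{\bf Problem:} {\it Determine $H^*(\Mg_\kappa)$ for all $X$, $r$, $\cD$ and $\kappa$.}\medskip

The algebraic computations rest on purity, which reduces Betti numbers to point counts. There is no such argument here: already for $X$ itself the even and odd classes cancel in every Euler characteristic when $b=0$.

\subsection{Theta functions and the main theorem}

Put $y=t^{2r}q$ and
$$\vartheta(x)=\prod_{n\geq1}(1-xy^{n-1})(1-x^{-1}y^n)\ ,$$
$$B_d=\prod_{n\geq1}(1-y^n)^{-r}\sum_{\substack{k\in\Z^r\\k_1+\dots+k_r=d}}t^{\sum_{a<a'}(k_a-k_{a'})}\,y^{\frac12(\sum k_a^2-d^2/r)}\ .$$
Note that $B_d=B_{-d}=B_{d+r}$. The ring $R=H^*(BG)=\Q[c_2,\dots,c_r]$ acts on $H^*(\Mg_\kappa)$ through the Chern classes of the derived fibre of the universal sheaf at a point of $X$.

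\begin{thry}\label{main}
For $X$, $g$, $r$, $\cD$ as above one has
\begin{equation}\label{formula}
\sum_\kappa P_t(\Mg_\kappa)\,q^\kappa=(1-t)\prod_{a=1}^r\frac{\vartheta(-t^{2a-1})}{\vartheta(t^{2a})}\ \prod_{i=1}^bB_{d_i}\ .
\end{equation}
Moreover $H^*(\Mg_\kappa)$ is a free $R$-module, and it injects into the cohomology of the stack of direct sums of $r$ sheaves of rank one.
\end{thry}

For instance, $r=2$, $b=0$, $\kappa=1$ gives $(1+t)(1+t^3)(1+t^5)/(1-t^2)$. Up to elementary factors, the right hand side of (\ref{formula}) is a quotient of Jacobi theta functions, times theta series of the lattice $A_{r-1}$ divided by powers of the Dedekind function. This is the kind of modularity predicted by Vafa and Witten \cite{VW}.

\begin{co}\label{cor}
Normalize $0\leq d_i<r$ and put $\kappa_0=\sum d_i(r-d_i)/2r$. The instanton moduli space $\cM_\kappa$ is non-empty if and only if $\kappa\geq\kappa_0$, and it is then connected. The equivariant Betti numbers of $\cA^\ASD_\kappa$ in degrees $\leq2r-4$ are given by (\ref{formula}).
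\end{co}

The proof compares two bounds. After a deformation, $X$ is a blown-up Hopf surface. We stratify $\Mg_\kappa$ by the charge carried by a real circle $\gamma\subset X$. The concentration theorem (Theorem \ref{conc}) identifies the homology of the stack of sheaves which are locally free along $\gamma$. This gives an upper bound for the Betti numbers. Torus localization then shows that the bound is attained. The analysis is needed only for locally free sheaves, because of a transfer principle explained in section \ref{transfer}.

We use the Betti numbers of framed moduli spaces computed by Nakajima and Yoshioka \cite{NY}; the factor $B_d$ is Yoshioka's blowup factor. The perturbation method of section \ref{taubes} is due to Taubes \cite{Ta}. The idea of describing instanton spaces by cutting along long necks appears in the work of Santos \cite{Sa}. Lemma \ref{source} is a relative of the continuity theorem of Buchdahl, Teleman and Toma \cite{BTT}.

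\section{Spaces of local modifications. The transfer principle}

\subsection{Modifications along a real curve}

Let $\pi:S\to\P^2$ be the blowup at $b\geq0$ distinct points $p_i$ of the line $A=\{z_1=0\}\subset\C^2$. Let $\cF_\kappa(S)$ be the moduli space of torsion-free sheaves of rank $r$, with $c_1=\sum d_ie_i$ and charge $\kappa$, trivialized on the line at infinity. It is smooth and quasi-projective. For a compact set $Z\subset A$ containing the $p_i$, let $Q_\kappa(Z)\subset\cF_\kappa(S)$ be the set of sheaves whose trivialization extends to $S\setminus\pi^{-1}(Z)$. It is a closed subset of a Quot scheme, hence compact, and it depends only on the germ of $\C^2$ along $Z$. For $b=0$ we write $Q^0_\kappa(Z)$; this is the space of quotients of $\cO^r$ of length $\kappa$ supported on $Z$.

We need the following result of \cite[section 3]{NY}. Let $b\leq1$ and let $Z$ be a point. Then $Q_\kappa(Z)\subset\cF_\kappa(S)$ is a homotopy equivalence, and
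\begin{equation}\label{NY}
\sum_\kappa P_t(Q_\kappa(Z))q^\kappa=\prod_{a=1}^r\prod_{n\geq1}\frac1{1-t^{-2a}y^n}\ \prod_{i=1}^bB_{d_i}\ .
\end{equation}

\begin{pr}\label{local}
\begin{enumerate}
\item If $Z$ is a circle then, coefficientwise,
$$\sum_\kappa P_t(Q_\kappa(Z))q^\kappa\leq\Pi\prod_{i=1}^bB_{d_i}\ ,\qquad\Pi:=\prod_{a=1}^r\prod_{n\geq1}\frac{1+t^{1-2a}y^n}{1-t^{-2a}y^n}\ .$$
\item If $Z$ is an arc and $x\in Z$, then $Q^0_\kappa(x)\subset Q^0_\kappa(Z)$ is a homology isomorphism.
\end{enumerate}
\end{pr}

\begin{proof}
Let $\lambda\in\C^*$ act on $\C^2$ by $(\lambda^{r+1}z_1,z_2)$ and on the trivialization by $\mathrm{diag}(\lambda,\dots,\lambda^r)$. The fixed sheaves are direct sums of invariant rank one sheaves. The fixed locus of $S\setminus\ell_\infty$ consists of the proper transform of $A$ and of one point on each exceptional curve, with opposite tangent weights. Invariant ideals supported at such a point are monomial. Hence the fixed components of $\cF_\kappa(S)$ are
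$$\prod_{a,n}\Sym^{m_{a,n}}(A)\times\{(\sigma_1,\dots,\sigma_b)\}\ .$$
A point $w$ of the factor $(a,n)$ stands for the ideal $(z_1^n,z_2-w)$ in the $a$-th summand. The discrete label $\sigma_i$ records the degrees of the summands on the $i$-th exceptional curve and the monomial ideals at its isolated fixed point.

A sheaf has a limit as $\lambda\to\infty$ if and only if it lies in $Q_\kappa(Z)$ for some finite $Z\subset A$. Sufficiency follows from compactness. For necessity, the direct image of $E(-n\sum e_i)$, $n\gg0$, reduces us to $b=0$. In terms of ADHM data $(B_1,B_2,I,J)$, all invariants involving $B_1$ or $J$ have positive weight. They must vanish, which is the assertion. The support on $A$ is invariant, so it is unchanged in the limit.

By the Bia\l ynicki-Birula theorem, $Q_\kappa(Z)$ is therefore filtered by affine bundles over the spaces $\prod\Sym^{m_{a,n}}(Z)$. This proves (2).

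Modifications at different points are independent. Looking at a generic point of a fixed component, we see that the rank of the affine bundle has the form $\sum m_{a,n}\nu(a,n)+\sum\nu(\sigma_i)$. When $Z$ is a point the filtration is an affine paving. Comparing with (\ref{NY}) for $b=0$ shows that the $\nu(a,n)$ are, for fixed $n$, the numbers $rn-1,\dots,rn-r$. Comparing for $b=1$ shows that the labels $\sigma_i$ have generating series $B_{d_i}$. Now (1) follows from $\sum_mP_t(\Sym^mS^1)x^m=(1+tx)/(1-x)$.
\end{proof}

\subsection{The transfer principle}\label{transfer}

Torsion-free sheaves on a non-algebraic surface have $\kappa\geq0$ \cite{BL}. Consider a smooth stack of torsion-free sheaves of charge $\kappa$ on the fibres of a family of such surfaces over a real manifold $J$, possibly with boundary. A stack $\cY$ of pairs $(E,\alpha)$, with $\alpha$ an auxiliary datum, will be called \emph{admissible} if it is open in a Fr\'echet fibre bundle over this stack, and is defined by
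\begin{itemize}
\item conditions on $(E^\vv,\alpha)$, and
\item the requirement that the singular points of $E$ lie in an open set $U$, where the sets $U$ form a trivial bundle over $J$.
\end{itemize}
We denote by $\cY^\lf_k$ the stack of pairs satisfying the conditions of the first kind, with $E$ locally free of charge $k$.

The length $j$ of $E^\vv/E$ equals that of $\mathcal Ext^1(E,\cO)$, so it is upper semicontinuous. Over a reduced base on which it is constant, the relative $\mathcal Ext^1$ is flat and the double duals form a family of bundles. So the locus with given $j$ is a relative Quot space over $\cY^\lf_{\kappa-j}$. Subdivide it by the multiplicities of the support, and then by the iterated singular loci of the punctual Quot schemes. We obtain a finite stratification of $\cY$ by submanifolds with complex normal bundles. Each stratum is a bundle with finite-dimensional fibre over
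\begin{equation}\label{stratum}
\cY^\lf_{\kappa-j}\times\Conf(U)\ ,
\end{equation}
where $\Conf$ is a space of configurations of points with multiplicities. The group of local automorphisms of a bundle is connected, so the homology of the fibres is a local system pulled back from $\Conf(U)$.

A tower of vector spaces $(H^m)$ is \emph{pro-zero} if for every $m$ some transition map $H^{m'}\to H^m$ vanishes. A \emph{pro-isomorphism} is a map of towers with pro-zero kernel and cokernel. The five lemma holds for pro-isomorphisms.

\begin{lm}\label{tr}
Let $f:\cY\to\cY'$ be a map of admissible stacks obtained by relaxing conditions, forgetting $\alpha$, or enlarging $J$. Suppose that $U\to U'$ is fibrewise an isotopy equivalence, and that $\cY^\lf_k\to\cY'^\lf_k$ is a homology isomorphism for all $k\leq\kappa$. Then $f$ is a homology isomorphism. The same holds for towers and pro-isomorphisms.
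\end{lm}

\begin{proof}
By (\ref{stratum}) and the Serre spectral sequence, $f$ has the required property on each stratum. It is transversal to the strata. Add the strata one at a time, using the Thom isomorphism and the five lemma.
\end{proof}

\section{The proof of the main theorem}

\subsection{Deformation invariance}

\begin{pr}\label{inv}
For small $\varepsilon$ the stack $\Mg^\varepsilon_\kappa$ is smooth of dimension $2r\kappa$, and $\Bg^\varepsilon_\kappa\simeq\cA^\ASD_\kappa/\!/\cG$. The $R$-module $H^*(\Mg^\varepsilon_\kappa)$ does not depend on $\varepsilon$, and is invariant under deformations of $(X,g,\cD)$ with $\deg K<0$. The bound on $\varepsilon$ depends only on $\mu(K_X)$, the volume, and the constant $\delta$ of Proposition \ref{ret}.
\end{pr}

\begin{proof}
The slope condition is open by Lemma \ref{metrics}. If $2\varepsilon<-\mu(K_X)$, then $\mathrm{Ext}^2(E,E)^\vee=\mathrm{Hom}(E,E\otimes K_X)=0$. This gives smoothness, also in families, and Riemann--Roch gives the dimension.

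Consider the stack of pairs $(V,h)$, where $V\in\Bg^\varepsilon_\kappa$ and $h$ is a unimodular metric with $|K_h|<\varepsilon$ (see section \ref{herm}). By Lemma \ref{metrics} it is a submersion onto $\Bg^\varepsilon_\kappa$ with weakly contractible fibres, hence a weak equivalence. It is also the homotopy quotient by $\cG$ of the space of integrable unitary connections with $|K|<\varepsilon$. The deformation of Proposition \ref{ret} multiplies $F^+$ by $1-\theta$. So it preserves this space and retracts it onto $\cA_\kappa^\ASD$.

By Lemma \ref{var}, the equivariant homotopy type of $\cA^\ASD_k$ is constant in families. Lemma \ref{tr} now gives both invariance statements.
\end{proof}

By Kato's theorem \cite{Ka}, $X$ has arbitrarily small deformations which are blown-up primary Hopf surfaces. Those with given $b$ form a connected family. Each of them has a Gauduchon metric with $\deg K<0$, because a primary Hopf surface has a non-zero effective anticanonical divisor and the exceptional curves can be given small area. Such metrics form a convex set and persist under small deformations. Line bundles extend to deformations, since $p_g=0$. It therefore suffices to prove Theorem \ref{main} for one blown-up Hopf surface and one metric, for each $b$ and each $\kappa$. (The injectivity statement will follow for all $X$ from freeness and Lemma \ref{loc}.)

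\subsection{The concentration theorem}

In this section $X=(\C^2\setminus0)/\langle e^L\rangle=(\R/L\Z)\times S^3$, with the product metric and cylinder coordinate $u=\log|z|$, and $\cD=\cO$. Consider the two disjoint circles
$$\gamma=\{z_2=0,\ z_1\in\R_{>0}\}\ ,\qquad\gamma'=\{z_1=0,\ z_2\in\R_{>0}\}\ .$$
Let $\Mg^\circ_\kappa\subset\Mg_\kappa$ be the open substack of sheaves which are locally free along $\gamma$. Let $\Qg_\kappa$ be the topological stack of pairs $(V,E)$, where $V$ is a flat $G$-bundle and $E\subset V$ is a subsheaf of colength $\kappa$ with $V/E$ supported on $\gamma'$. It is a bundle with fibre $Q^0_\kappa(S^1)$ over the quotient stack $G/\!/G$ for the conjugation action.

\begin{thry}\label{conc}
The map $\Qg_\kappa\to\Mg^\circ_\kappa$ is a homology isomorphism.
\end{thry}

\begin{proof}
{\it Step 1. A tower of models.} Fix $N>3\kappa+2$. We will choose sequences $\delta_m\downarrow0$ and $\Lambda_m\uparrow\infty$, with $\delta_m<1/m$, and consider only large $m$. Let $J_m$ be the set of $\ell=(\ell_i)_{i\in\Z/N}$ with all $\ell_i>\Lambda_m$. To $\ell$ we associate the Hopf surface with $L=\sum\ell_i$, marked by slices $u_i$ with $u_{i+1}-u_i=\ell_i$. Put
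$$S_i=[u_i-m,u_i+m]\times S^3\ .$$
Let $x_i\in\gamma'$ be the point midway between $u_i$ and $u_{i+1}$. Let $W$ be a closed ball of small fixed radius, centred on $\gamma$ midway between $u_0$ and $u_1$. Let $0\leq\chi\leq1$ be a function with support $W$.

Consider triples $(\ell,E,h_0)$, where $E$ has charge $\kappa$ and is locally free on $\gamma\cup W$, and $h_0$ is a unimodular metric on $E|_W$. By Lemma \ref{source} there is a unique metric $h$ on $E^\vv$ with
$$K_h+\chi\log(h/h_0)=0\ ,$$
and it varies continuously away from the singular points. Let $\cY^m$ be the admissible stack of triples with $\sup_W|\log(h/h_0)|<\delta_m$.

A point of $\cY^{m,\lf}_k$ amounts to $\ell$, an integrable unitary connection, and a small trace-free Hermitian endomorphism $s$ on $W$ with $K=-\chi s$. Proposition \ref{ret} retracts this stack onto the instantons, replacing $s$ by $(1-\theta)s$. By Lemmas \ref{var} and \ref{tr}, $H_*(\cY^m)\simeq H_*(\Mg^\circ_\kappa)$, compatibly with the transition maps. Taking for $h_0$ the flat metric gives a substack $\Qg^m\subset\cY^m$ homotopy equivalent to $\Qg_\kappa$. So it suffices to show that the tower $H_*(\cY^m,\Qg^m)$ is pro-zero.

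\medskip{\it Step 2. An open cover.} For $\emptyset\neq I\subset\Z/N$ let $\cY^m_I\subset\cY^m$ be the open substack on which, for all $i\in I$,
\begin{equation}\label{slab}
E\hbox{ is locally free on }S_i\ ,\qquad\|F_h\|_{C^m(S_i)}<1/m\ .
\end{equation}
Normalize the energy so that an instanton of charge $k$ has energy $k$. The energy of $h$ is less than $\kappa+1$. The $N$ cylinders of length $\Lambda_m/2$ centred at the $u_i$ are disjoint and miss $W$, so $h$ is anti-self-dual on them. One of them contains no singular point and has energy less than $1/2$. An instanton on $\R\times S^3$ with energy at most $1/2$ is flat. By Uhlenbeck's compactness theorem \cite{DK}, (\ref{slab}) holds for this index if $\Lambda_m$ is large enough. Thus the $\cY^m_{\{i\}}$ cover $\cY^m$. We also take $\delta_m$ so small that (\ref{slab}) is automatic in charge $0$, where the energy is $O(\delta_m^2)$.

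Put $\Qg^m_I=\Qg^m\cap\cY^m_I$. Since $N$ does not depend on $m$, the Mayer--Vietoris sequence reduces us to showing that $H_*(\cY^m_I,\Qg^m_I)$ is pro-zero for each $I$. We fix $I$.

\medskip{\it Step 3. Reduction to locally free sheaves.} Blow up $X\times\C$ at the points $(x_i,0)$, $i\in I$, and restrict to $\tau\in[0,1)\subset\C$. The fibre over $\tau>0$ is $X$. The fibre over $0$ is the blowup of $X$ with a plane attached, along its line at infinity, to each exceptional curve. Let $\partial^m$ be the stack of the following data: a point $(\ell,V,h_0)$ of $\cY^{m,\lf}_0$, and torsion-free sheaves on the planes, of total charge $\kappa$, identified at infinity with the fibres $V_{x_i}$. Such data define a sheaf on the central fibre.

Its obstruction space vanishes, since $H^2(X,\mathcal End\,V)=0$ and framed sheaves on $\P^2$ satisfy $\mathrm{Ext}^2(E,E(-1))=0$. So the stack of sheaves on the fibres is smooth over $\tau$ at these points. By Lemma \ref{source},
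$$\bar\cY^m:=\partial^m\cup\big(\cY^m_I\times(0,1)\big)$$
is open in the stack of sheaves endowed with a metric on $W$. It has boundary $\partial^m$, and it has the homotopy type of $\cY^m_I$.

It is admissible. Indeed, the singular points lie in the affine planes for $\tau=0$, and in $X\setminus(\gamma\cup W\cup\bigcup_{i\in I}S_i)$ for $\tau>0$. The latter set is a union of open balls, each containing one of the $x_i$, $i\in I$. After rescaling by $1/\tau$ about $x_i$, these balls form a trivial bundle together with the affine planes.

Let $\Qg_x\subset\Qg^m_I$ be the locus where $V/E$ is supported at the points $x_i$, $i\in I$. This inclusion is a homology isomorphism by Proposition \ref{local}\,(2). Rescaling the quotients by $\tau$ extends it to a map $\Qg_x\times[0,1)\to\bar\cY^m$. At $\tau=0$ we get a homotopy equivalence $\Qg_x\to\partial^m$, because $\cY_0^{m,\lf}$ retracts onto the flat bundles and $Q^0_k(x)\simeq\cF_k(\P^2)$.

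It thus suffices to prove that $H_*(\partial^m)\to H_*(\bar\cY^m)$ is a pro-isomorphism. By Lemma \ref{tr} we only have to do this for the locally free parts, in each charge $k\leq\kappa$.

\medskip{\it Step 4. Cutting and gluing connections.} Let $\cC^m$ be the stack of pairs $(\ell,A)$, where $A$ is any $G$-connection of charge $k$ with
$$\|F_A^+\|_\sharp<1/m\ ,\qquad\|F_A\|_{C^m(S_i)}<1/m\quad(i\in I)\ .$$
The norm $\|\cdot\|_\sharp$ is defined in section \ref{taubes}. The Chern connection gives a map $(\cY^m_I)^\lf_k\to\cC^m$. By Proposition \ref{ret}, for $m'\gg m$ the deformation to instantons starting at level $m'$ stays in level $m$, in both towers. So this map is a pro-isomorphism on homology.

Let $\cP$ be the stack of cyclic sequences $(A_i)_{i\in I}$ of instantons on $S^4=\C^2\cup\infty$, of total charge $k$, together with isomorphisms from the fibre of each $A_i$ at $\infty$ to the fibre of the next one at $0$. By Donaldson's theorem \cite{Do}, based instantons on $S^4$ are the same as framed bundles on $\P^2$. Identifying the fibres at $0$ and $\infty$ by parallel transport, we get $\partial^{m,\lf}_k\simeq\cP$.

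Define $c:\cC^m\to\cP$ as follows. Flatten $A$ near the slices $u_i$, $i\in I$ (section \ref{taubes}), and cut along them. Close the pieces with caps carrying flat connections, and apply Proposition \ref{ret}. The capped cylinders are conformal to $S^4$.

For the opposite direction, consider a compact family of connections on capped cylinders which are anti-self-dual near the caps. Lengthen the cylinders conformally, so that the new caps are small balls about the poles. The norm $\|F^+\|_\sharp$ changes by a bounded factor. The curvature on the new caps, and on adjacent collars of any fixed length, tends to zero in $C^\infty$. We can therefore flatten there with arbitrarily small error, remove the caps, and glue the pieces cyclically using the isomorphisms at the poles. This defines a map $\mathrm{gl}$ from any compact family in $\cP$ to $\cC^m$, unique up to homotopy.

We have $c\circ\mathrm{gl}\simeq\mathrm{id}$, by applying Proposition \ref{ret} to the flattening homotopy on the caps. Conversely, take a compact family in $\cC^{m'}$, with $m'$ large in terms of $m$ only. Flatten it near the $u_i$ and insert long flat cylinders there; this is a homotopy in $\cC^m$. On the capped pieces, the deformation $A_\theta$ satisfies $F^+(A_\theta)=(1-\theta)F^+(A)$, so it stays anti-self-dual near the caps. Apply the preceding construction to the compact family of all $A_\theta$. At $\theta=0$ it only inserts more flat cylinder, and at $\theta=1$ it gives $\mathrm{gl}\circ c$. Hence $\mathrm{gl}\circ c$ is homotopic to the transition map, and $\mathrm{gl}_*:H_*(\cP)\to H_*(\cC^m)$ is a pro-isomorphism.

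\medskip{\it Step 5. The two gluing maps agree.} Take a compact family in $\partial^{m,\lf}_k$ with $V$ flat, and extend it to a family of holomorphic bundles $E_\tau$ for small $\tau$. It remains to show that the resulting family in $\cC^m$ is homotopic to the one given by $\mathrm{gl}$.

Call a smooth family of unitary connections on the total space of the degeneration \emph{adapted} if it is the given flat connection on the blowup of $X$, and the pull-back of the given instantons on the planes. On the fibre over $\tau$, an adapted family satisfies
$$|F^+|\leq C\sqrt\tau\,(\rho^2+\tau^2)^{-1}\ ,$$
where $\rho$ is the distance to the points $x_i$. Indeed, $(\rho^2+\tau^2)|F^+|$ is the norm of $F^+$ in a conformal metric with cylindrical necks. It is a Lipschitz function vanishing on both components of the central fibre, and every point of the fibre is within $O(\sqrt\tau)$ of one of them. Hence $\|F^+\|_\sharp=O(\sqrt\tau\,|\log\tau|)$, and the curvature tends to zero on the $S_i$. Adapted families form a convex set, so for small $\tau$ they are all homotopic in $\cC^m$.

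One adapted family is obtained by shrinking the instantons by the factor $\tau$, placing them at the $x_i$, and cutting them off at a fixed distance. Since dilations about the $x_i$ give a homotopy in $\cP$, this family is homotopic to $\mathrm{gl}$.

Another is given by the Chern connections of a smooth unimodular metric $h^*$ on the total space which extends the given metrics on the central fibre. Take $h_0=h^*|_W$, and put $f=(h^*)^{-1}h$. The inequality $(P+\chi)|\log f|\leq|K_{h^*}|$ of Lemma \ref{source} gives $\sup|f-1|\leq C\|K_{h^*}\|_\sharp\to0$. Applying $(\Delta+1)^{-1}$ to the standard inequality
$$P\,\mathrm{tr}f+|f^{-1/2}\partial f|^2\leq C(|K_h|+|K_{h^*}|)$$
gives $\||\nabla f|^2\|_\sharp\to0$. The mean curvature of $(1-\theta)h^*+\theta h$ is $O(|K_h|+|K_{h^*}|+|\nabla f|^2)$, and on the $S_i$ these metrics tend to the flat one. After normalizing determinants, they give a homotopy in $\cC^m$ from $h^*$ to $h$. This completes the proof.
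\end{proof}

\subsection{The upper bound}\label{upper}

Let $X$ be the Hopf surface of the previous section, and let $\pi:\hat X\to X$ be its blowup at $b$ distinct points $p_i\in\gamma$. Take $\cD=\cO(\sum d_ie_i)$.

Choose on $X$ a Gauduchon form $\omega$ which is flat near the $p_i$. To obtain it, write a Gauduchon form locally as a constant form plus $\partial\bar\alpha+\bar\partial\alpha$, with $\alpha$ vanishing to second order, and cut off $\alpha$ in a small ball. Since $b_2(X)=0$, this only rescales slopes. With flat coordinates $v$ at $p_i$ and a cutoff function $\beta$, put
$$\omega_\eta=\omega+\eta\sum_idd^c(\beta\log|v|^2)\ .$$
For small $\eta>0$ this is a Gauduchon metric on $\hat X$ with $\deg K<0$. Near the exceptional curves it is the scalar-flat K\"ahler metric of Burns. So the scalar curvature, the self-dual Weyl tensor and the Sobolev constant are bounded uniformly in $\eta$. By Propositions \ref{ret} and \ref{inv}, the allowed range of $\varepsilon$ can be taken independent of $\eta$.

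Let $\Ng$ be the stack of sheaves $E$ of charge $\kappa$ on $\hat X$ such that $(\pi_*E)^\vv$ satisfies the slope condition with constant $\varepsilon$. It is open, because the sheaves $\pi_*E(-n\sum e_i)$ form a flat family for $n\gg0$. If $0\to E_1\to E\to E_2\to0$ has torsion-free terms, and $\xi=c_1(E_1)/r_1-c_1(E_2)/r_2$, then
$$\kappa=\kappa(E_1)+\kappa(E_2)-\frac{r_1r_2}{2r}\xi^2\ .$$
So $\xi$ is bounded, and the slopes for $\omega$ and $\omega_\eta$ agree up to $O(\eta)$. For small $\eta$ we obtain
$$\Mg^{\varepsilon/2}_\kappa(\hat X)\subset\Ng\subset\Mg^{2\varepsilon}_\kappa(\hat X)\ .$$
Therefore $\Ng$ is smooth and $H^*(\Mg_\kappa(\hat X))$ is a direct summand of the $R$-module $H^*(\Ng)$.

For $E\in\Ng$ let $E'$ be the sheaf on $X$ which agrees with $E$ outside $\gamma$ and is locally free along $\gamma$. Put $j=\kappa-\kappa(E')$. Up to a constant, $j$ is the length on $\gamma$ of the singularities of $\pi_*E(-n\sum e_i)$. As in section \ref{transfer}, it is upper semicontinuous, and $E'$ varies continuously where $j$ is constant.

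A neighbourhood of $\gamma$ is biholomorphic to a neighbourhood of a circle in $A\subset\C^2$, and bundles are trivial near $\gamma$. So the locus with given $j$ is a bundle over $\Mg^\circ_{\kappa-j}$ with compact fibre $Q_j(S^1)$. Its monodromy is trivial, since the loop group of $\mathrm{SL}(r,\C)$ is connected. The real dimensions of $\Ng$ and $\Mg^\circ_{\kappa-j}$ differ by $4rj$. By Poincar\'e duality, the cohomology with supports in this locus is computed by a spectral sequence starting from
$$H^*(\Mg^\circ_{\kappa-j})\otimes H_{4rj-*}(Q_j(S^1))\ .$$
By Theorem \ref{conc}, $H^*(\Mg^\circ_k)$ is computed by a spectral sequence starting from $H^*(G/\!/G)\otimes H^*(Q^0_k(S^1))$. Define the action of $R$ at a point outside $\gamma\cup\gamma'$; then all these are spectral sequences of $R$-modules. Recall that $H^*(G/\!/G)$ is the tensor product of $R$ with an exterior algebra on generators of degrees $3,5,\dots,2r-1$. We have proved:

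\begin{pr}\label{up}
$H^*(\Ng)$ is obtained by successive spectral sequences of $R$-modules from the free module
$$M_\kappa=\bigoplus_jH^*(G/\!/G)\otimes H^*(Q^0_{\kappa-j}(S^1))\otimes H_{4rj-*}(Q_j(S^1))\ .$$
\end{pr}

Passing from $H^*(Q_j)$ to $H_{4rj-*}(Q_j)$ replaces $t$ by $t^{-1}$ and fixes $y$. It fixes $B_d$, by the symmetry $k_a\mapsto k_{r+1-a}$. So Proposition \ref{local} gives
\begin{equation}\label{bound}
\sum_\kappa P_t(M_\kappa)q^\kappa\leq\prod_{a=2}^r\frac{1+t^{2a-1}}{1-t^{2a}}\ \Pi(t,y)\,\Pi(t^{-1},y)\prod_iB_{d_i}\ ,
\end{equation}
and the right hand side is that of (\ref{formula}).

\subsection{Localization. The end of the proof}

Let $X$ again be as in Theorem \ref{main}. Let $T\subset G$ be the diagonal torus, and $\Mg^T_\kappa$ the stack of sheaves in $\Mg_\kappa$ with an ordered decomposition into rank one summands. The symmetric group $\mathfrak S_r$ acts on it.

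\begin{lm}\label{loc}
The map $H^*(\Mg_\kappa)\to H^*(\Mg^T_\kappa)^{\mathfrak S_r}$ becomes an isomorphism over the fraction field of $R$. One has
\begin{equation}\label{rank}
\sum_\kappa\mathrm{rank}_RH^*(\Mg_\kappa)\,q^\kappa=2^{r-1}\prod_{n\geq1}\Big(\frac{1+q^n}{1-q^n}\Big)^{2r}\prod_iB_{d_i}\big|_{t=1}\ .
\end{equation}
\end{lm}

\begin{proof}
By Lemma \ref{reg}, the based instanton moduli space $\tilde\cM_k$ is a finite-dimensional $G$-manifold. By Proposition \ref{inv} and (\ref{stratum}), each stratum of $\Mg_\kappa$ is homotopy equivalent to $Y/\!/G$, where $Y$ is a finite-dimensional $G$-manifold fibred over $\tilde\cM_{\kappa-j}\times\Conf(X)$. Its preimage in $\Mg^T_\kappa$ is homotopy equivalent to $Y^T/\!/T$.

The action of $R$ on $H^*_G(Y)$ differs from the standard one by nilpotent classes, since the difference is supported where a singular point meets the chosen point of $X$. So Borel's localization theorem shows that $H^*_G(Y)\to H^*_T(Y^T)^{\mathfrak S_r}$ is an isomorphism over the fraction field. Under the Thom isomorphisms, restriction is this map multiplied by the Euler class of the part of the normal bundle with non-zero $T$-weights. That class is invertible over the fraction field. The first assertion follows from the five lemma.

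The components of $\Mg^T_\kappa$ are indexed by the Chern classes of the summands. They are homotopy equivalent to
$$BT\times(S^1)^{r-1}\times X^{[k_1]}\times\dots\times X^{[k_r]}\ .$$
Thus the rank is the sum of the Betti numbers of these spaces with $BT$ omitted. G\"ottsche's formula holds for all compact complex surfaces \cite{dCM}. It gives the series $\prod(1+q^n)^2(1-q^n)^{-2-b}$ for the total Betti numbers of the $X^{[k]}$. Summing over the first Chern classes gives (\ref{rank}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may work on $\hat X$. Divide the right hand side of (\ref{bound}) by $P_t(R)$ and put $t=1$. The result is the right hand side of (\ref{rank}). Hence
$$\mathrm{rank}\,M_\kappa\leq\mathrm{rank}\,H^*(\Mg_\kappa)\leq\mathrm{rank}\,H^*(\Ng)\leq\mathrm{rank}\,M_\kappa\ .$$
The bounds in Proposition \ref{local} are finite-dimensional in each charge, so equality of ranks forces equality in (\ref{bound}). A non-zero differential between free $R$-modules lowers the rank. So all spectral sequences in Proposition \ref{up} degenerate, and $H^*(\Ng)$ is free with the Poincar\'e series of $M_\kappa$. Its direct summand $H^*(\Mg_\kappa)$ has the same rank, hence is equal to it. This proves (\ref{formula}) and freeness. Injectivity follows from Lemma \ref{loc}.
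\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Quot scheme of length $j$ quotients of a rank $r$ bundle has dimension $(r+1)j$ \cite{EL}. So the sheaves which are not locally free have complex codimension at least $r-1$ in $\Mg_\kappa$. At $t=0$, with $q$ fixed, the series (\ref{formula}) is $q^{\kappa_0}/(1-q)$. Now use $\Bg^\varepsilon_\kappa\simeq\cA^\ASD_\kappa/\!/\cG$.
\end{proof}

\section{Appendix}

\subsection{Almost anti-self-dual connections}\label{taubes}

Here $F$ denotes the trace-free curvature. A metric is \emph{regular} if, for every projectively ASD connection $A$ on every bundle, $d_A$ is injective on self-dual forms with values in $\mathfrak{su}(E)$.

\begin{lm}\label{reg}
A Gauduchon metric with $\deg K_X<0$ on a class VII surface is regular.
\end{lm}

\begin{proof}
Let $\phi=\psi\omega+\beta-\beta^*$ be closed, with $\beta$ of type $(2,0)$. Then $\bar\partial_A\partial_A(\psi\omega)=0$, so $\psi$ is in the kernel of the adjoint of $\Lambda\bar\partial_A\partial_A$. This operator has index zero, and its kernel consists of the parallel sections. These also lie in the kernel of the adjoint, by the Gauduchon condition. So $\psi$ is parallel. Then $\mathrm{tr}(\psi\phi)$ is closed and self-dual, and $b_+=0$ gives $\psi=0$. Finally $\beta$ is a holomorphic section of $\mathcal End\,E\otimes K_X$, which is polystable of negative degree.
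\end{proof}

Following Taubes \cite{Ta}, put
$$\|\xi\|_\sharp=\sup\,(\Delta+1)^{-1}|\xi|\leq\sup|\xi|\ .$$
A \emph{capped cylinder} is $[0,\ell]\times S^3$ closed by two copies of a fixed rotationally symmetric cap of positive scalar curvature. On capped cylinders, and on $(\R/L\Z)\times S^3$ with $L\geq1$, the norm is uniformly equivalent to $\sup_x\int_{B(x,1)}d(x,\cdot)^{-2}|\xi|$.

\begin{pr}\label{ret}
Consider one of the following classes:
\begin{itemize}
\item[(a)] all connections on capped cylinders and on the products $(\R/L\Z)\times S^3$;
\item[(b)] connections of charge at most $\kappa$, for a compact family of regular metrics or for the metrics $\omega_\eta$ with $\eta$ small.
\end{itemize}
There is $\delta>0$ with the following property. Suppose $\|F_A^+\|_\sharp<\delta$, and in case (b) also $\|F_A^+\|_{L^2}<\delta$. Then there is a canonical path $A_\theta$, $0\leq\theta\leq1$, with $A_0=A$ and
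$$F^+(A_\theta)=(1-\theta)F^+(A)\ .$$
It is gauge equivariant, depends continuously on $A$ and on the metric, and is constant if $F_A^+=0$. In case (a), if $\|F_A^+\|_\sharp\to0$ and $F_A\to0$ in $C^\infty$ on an open set, then $F(A_\theta)\to0$ in $C^\infty$ on its compact subsets.
\end{pr}

\begin{proof}
Put $D=d_A^+d_A^*$ on self-dual forms. The Weitzenb\"ock formula reads
$$2D\phi=\nabla^*\nabla\phi+w\phi+F^+*\phi\ ,\qquad w=\tfrac13\mathrm{scal}-2W^+\ .$$
We claim that, with a uniform constant,
\begin{equation}\label{est}
\sup|\phi|\leq C\|D\phi\|_\sharp\ .
\end{equation}
In case (a), $w$ is uniformly positive. Then (\ref{est}) follows from Kato's inequality and the maximum principle, the term $F^+*\phi$ being absorbed.

In case (b), suppose that $\sup|\phi_n|=1$, while $\|D\phi_n\|_\sharp$ and both norms of $F^+(A_n)$ tend to zero. The same argument and the uniform Sobolev inequality give $1\leq o(1)+C\|\phi_n\|_{L^3}$. Moreover $\|d^*_{A_n}\phi_n\|_{L^2}\to0$, and $\|\nabla\phi_n\|_{L^2}$ is bounded. By the weak compactness theorem \cite{Se}, a subsequence of $A_n$ converges modulo gauge, away from finitely many points, to an instanton for a regular metric. (If $\eta\to0$, this is the metric $\omega$ on $X$.) The $\phi_n$ converge to a non-zero bounded closed self-dual form, which is closed across the finite set. This contradicts regularity.

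Applying $(\Delta+1)^{-1}$ to $\frac12\Delta|\phi|^2+|\nabla\phi|^2=\langle\nabla^*\nabla\phi,\phi\rangle$, and using (\ref{est}), we get
$$\||\nabla\phi|^2\|_\sharp\leq C\|D\phi\|_\sharp^2\ .$$
Put $A_\theta=A+d_A^*\phi$. The equation to be solved is
$$D\phi=-\theta F_A^+-(d_A^*\phi\wedge d_A^*\phi)^+\ .$$
For small $\delta$ this is a contraction in the unknown $D\phi$, in the completion of the smooth forms for $\|\cdot\|_\sharp$. The solution $\phi$ is continuous, lies in $W^{1,2}$, and satisfies $\sup|\phi|\leq C\|F_A^+\|_\sharp$. It solves a system with principal part the Laplacian and quadratic growth in the gradient. Continuous weak solutions of such systems are smooth, and those of small oscillation satisfy interior estimates \cite{LU}. This gives smoothness and the last assertion. The linearized equation is invertible by the same estimates, so continuity follows from uniqueness and the implicit function theorem.
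\end{proof}

\begin{lm}\label{var}
Along a path of regular metrics $g_s$, the $\cG$-equivariant homotopy type of $\cA^\ASD_k$ is constant. The inclusion of a fibre in the parametrized space is an equivariant homotopy equivalence.
\end{lm}

\begin{proof}
The curvature of an instanton satisfies $|\nabla^*\nabla F|\leq C(|F|+|F|^2)$ and the refined Kato inequality $|\nabla|F||^2\leq\frac23|\nabla F|^2$ \cite{Ra}. For $f=(|F|^2+a^2)^{1/2}$ these give
$$\Delta f+\frac{|\nabla f|^2}{2f}\leq C(|F|+|F|^2)\ .$$
Integrating and letting $a\to0$, we bound $|F|^{1/2}$ in $W^{1,2}$. Hardy's inequality then gives $\|F\|_\sharp\leq C(k)$. So a $g_s$-instanton has self-dual curvature $O(|s-s'|)$ for $g_{s'}$, in both norms of Proposition \ref{ret}. For $|s-s'|$ below a uniform bound we obtain equivariant maps from $g_s$-instantons to $g_{s'}$-instantons. They are continuous in $(s,s')$ and equal to the identity for $s=s'$. This proves the lemma.
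\end{proof}

Finally we define \emph{flattening}. Let $A$ have small curvature on $[-2,2]\times S^3$. Use the Coulomb gauge on the central slice, which is unique up to a constant, and extend it by the temporal gauge. Then $A=d+\alpha$, with $\alpha$ bounded in terms of the curvature. Replace $\alpha$ by $(1-\theta\beta)\alpha$, where $0\leq\theta\leq1$ and $\beta$ is a cutoff function equal to $1$ on $[-1,1]$. On a cap with a collar, use the radial gauge instead. This homotopy is continuous and gauge equivariant, keeps the curvature small, and is constant on flat connections.

\subsection{Hermitian metrics with a prescribed source}\label{herm}

Fix a Hermite--Einstein metric on $\cD$. A metric on a bundle $V$ with determinant $\cD$ is \emph{unimodular} if it induces this metric. Put
$$K_h=i\Lambda F_h-\mu(V)\ ,\quad P=i\Lambda\bar\partial\partial\ ,\quad\log(h/h')=\log(h'^{-1}h)\ ,$$
and let $d(h,h')$ be the Hilbert--Schmidt norm of $\log(h/h')$. In the condition $|K_h|<\varepsilon$ we use the operator norm. For a smooth function $\chi\geq0$, not identically zero, and a metric $h_0$ on $\mathrm{supp}\,\chi$, consider the equation
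\begin{equation}\label{eq}
K_h+\chi\log(h/h_0)=0\ .
\end{equation}

\begin{lm}\label{source}
\begin{enumerate}
\item The equation (\ref{eq}) has a unique solution. It depends continuously on the data, and is unimodular if $h_0$ is. The solutions for $h_0$, $h'_0$ satisfy $\sup d(h,h')\leq\sup d(h_0,h_0')$. If $h_0$ is extended to $X$, then $(P+\chi)d(h,h_0)\leq|K_{h_0}|$.
\item Let $(E_n,h_{0,n})\to(E,h_0)$ in a flat family of torsion-free sheaves which are locally free on $\mathrm{supp}\,\chi$, with unimodular metrics. The complex structure and the metric of $X$ may vary. Then the solutions on $E_n^\vv$ converge in $C^\infty$, away from the singular points of $E$, to the solution on $E^\vv$. The same holds for the degeneration in the proof of Theorem \ref{conc}, with $V$ and the points $x_i$ in place of $E^\vv$ and the singular points.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Any two metrics satisfy $P|s|\leq\langle K_h-K_{h'},s\rangle/|s|$, where $s=\log(h/h')$ \cite[Chapter 3]{LT}. This gives the last inequality. For two solutions, the convexity of the distance in the symmetric space of metrics gives $(P+\chi)d(h,h')\leq\chi\,d(h_0,h'_0)$. The operator $P+\chi$ satisfies the maximum principle. We obtain uniqueness, invertibility of the linearization, and a $C^0$ bound. Metrics bounded in $C^0$ with bounded mean curvature satisfy interior estimates, so the continuity method of \cite[Chapter 3]{LT} gives existence. Taking the trace gives unimodularity.

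(2) On small balls around the singular points, choose a surjection from a trivial bundle onto the family. In the degenerate case, first twist by a high power of the ideal of the exceptional planes, which does not change the fibres with $\tau>0$. The quotient metrics have non-negative curvature. Patching, we obtain metrics $k_n$ on the locally free locus of $E_n$, with $k_n=h_{0,n}$ on $\mathrm{supp}\,\chi$ and $K_{k_n}\geq-C$. Away from the singular points they converge to a metric $k$ with singularities of polynomial growth.

Let $\varphi_n$ be the logarithm of the largest eigenvalue of $k_n^{-1}h_n$. It is bounded above near the singular points of $E_n$, and $(P+\chi)\varphi_n\leq C$. Hence $h_n\leq Ck_n$, uniformly in $n$. Since $h_n$ is unimodular, we get two-sided bounds away from the singular points of $E$. A subsequence converges there to a solution $h_\infty\leq Ck$. The function $d(h_\infty,h)$ is a subsolution of $P+\chi$ with at most logarithmic growth at finitely many points. Such singularities are removable in real dimension 4, so $h_\infty=h$.
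\end{proof}

\begin{lm}\label{metrics}
A bundle lies in $\Bg^\varepsilon_\kappa$ if and only if it has a unimodular metric with $|K_h|<\varepsilon$. The space of these metrics is then weakly contractible. The condition defining $\Mg^\varepsilon_\kappa$ is open in flat families.
\end{lm}

\begin{proof}
Such a metric bounds the slopes by the Chern--Weil formula. For the converse we use the theorem of Li, Zhang and Zhang \cite{LZZ}: a bundle on a compact Gauduchon manifold whose Harder--Narasimhan slopes are positive has a metric with $i\Lambda F>0$. Twisting by flat line bundles and dualizing, we get one metric with $K<\varepsilon$ and another with $K>-\varepsilon$.

Let $h_\lambda$ be the solution of (\ref{eq}) with $\chi=1/\lambda$. By the maximum principle for the extreme eigenvalues of $\log(h_\lambda/h_0)$, every constant upper or lower bound for $K_{h_0}$ holds for $K_{h_\lambda}$. By Lemma \ref{source}, the eigenvalues of $K_{h_\lambda}$ and $K_{h'_\lambda}$ differ by at most $2\lambda^{-1}\sup d(h_0,h'_0)$. So $|K_{h_\lambda}|<\varepsilon$ for large $\lambda$, uniformly for $h_0$ in any compact set. Moreover $h_\lambda\to h_0$ as $\lambda\to0$. Applying this homotopy to a disc of unimodular metrics filling a given sphere proves weak contractibility.

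For openness, take a metric $h$ on $E^\vv$ with $|K_h|<\varepsilon$. In a normal holomorphic frame at a singular point of $E$, the metric is $1+O(|v|^2)$ up to a scalar factor. Cutting off the second term with a logarithmic cutoff makes $h$ projectively flat near that point and keeps $|K_h|<\varepsilon$. Choose $\chi$ vanishing near the singular points and equal to $1$ on the support of $K_h$. Then $h$ solves (\ref{eq}) with $h_0=he^{K_h}$. By Lemma \ref{source}, the solutions on the double duals of nearby sheaves also satisfy $|K|<\varepsilon$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} E. Ballico, E. Gasparim, {\it On the meagerness of the set of irregular bundles on Hopf surfaces}, arXiv:2604.25238.
\bibitem{BL} C. B\u anic\u a, J. Le Potier, {\it Sur l'existence des fibr\'es vectoriels holomorphes sur les surfaces non-alg\'ebriques}, J. Reine Angew. Math. 378 (1987).
\bibitem{BH} P. Braam, J. Hurtubise, {\it Instantons on Hopf surfaces and monopoles on solid tori}, J. Reine Angew. Math. 400 (1989).
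\bibitem{BTT} N. Buchdahl, A. Teleman, M. Toma, {\it A continuity theorem for families of sheaves on complex surfaces}, J. Topology 10 (2017).
\bibitem{dCM} M. de Cataldo, L. Migliorini, {\it The Douady space of a complex surface}, Adv. Math. 151 (2000).
\bibitem{Do} S. Donaldson, {\it Instantons and geometric invariant theory}, Comm. Math. Phys. 93 (1984).
\bibitem{DK} S. Donaldson, P. Kronheimer, {\it The geometry of four-manifolds}, Oxford, 1990.
\bibitem{EL} G. Ellingsrud, M. Lehn, {\it Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. 37 (1999).
\bibitem{Ga} E. Gasparim, {\it Connected moduli of instantons on $S^3\times S^1$}, arXiv:2508.19039.
\bibitem{Go} L. G\"ottsche, {\it The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990).
\bibitem{Ka} Ma. Kato, {\it Compact complex manifolds containing ``global'' spherical shells I}, Proc. Int. Symp. Algebraic Geometry (Kyoto, 1977).
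\bibitem{LU} O. Ladyzhenskaya, N. Ural'tseva, {\it Linear and quasilinear elliptic equations}, Academic Press, 1968.
\bibitem{LZZ} C. Li, C. Zhang, X. Zhang, {\it Mean curvature positivity and rational connectedness}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{LT} M. L\"ubke, A. Teleman, {\it The Kobayashi--Hitchin correspondence}, World Scientific, 1995.
\bibitem{Mo} S. Mozgovoy, {\it Invariants of moduli spaces of stable sheaves on ruled surfaces}, arXiv:1302.4134.
\bibitem{NY} H. Nakajima, K. Yoshioka, {\it Lectures on instanton counting}, CRM Proc. Lecture Notes 38 (2004).
\bibitem{No} B. Noohi, {\it Homotopy types of topological stacks}, Adv. Math. 230 (2012).
\bibitem{OAI} OpenAI, {\it Global spherical shells on minimal surfaces of class VII}, preprint, 2026.
\bibitem{Ra} J. R\aa de, {\it Decay estimates for Yang--Mills fields: two new proofs}, in Global analysis in modern mathematics, Publish or Perish, 1993.
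\bibitem{Sa} J. P. Santos, {\it Holomorphic bundles on the blown-up plane and the bar construction}, arXiv:1212.6878.
\bibitem{Se} S. Sedlacek, {\it A direct method for minimizing the Yang--Mills functional over 4-manifolds}, Comm. Math. Phys. 86 (1982).
\bibitem{Ta} C. Taubes, {\it The stable topology of self-dual moduli spaces}, J. Differential Geom. 29 (1989).
\bibitem{Te1} A. Teleman, {\it Donaldson theory on non-K\"ahlerian surfaces and class VII surfaces with $b_2=1$}, Invent. Math. 162 (2005).
\bibitem{Te2} A. Teleman, {\it The pseudo-effective cone of a non-K\"ahlerian surface and applications}, Math. Ann. 335 (2006).
\bibitem{Te3} A. Teleman, {\it Instantons and curves on class VII surfaces}, Ann. of Math. 172 (2010).
\bibitem{Te4} A. Teleman, {\it Instanton moduli spaces on non-K\"ahlerian surfaces. Holomorphic models around the reduction loci}, arXiv:1411.4985.
\bibitem{VW} C. Vafa, E. Witten, {\it A strong coupling test of S-duality}, Nuclear Phys. B 431 (1994).
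\bibitem{Wi} E. Witten, {\it Instantons and the large $N=4$ algebra}, arXiv:2407.20964.
\bibitem{Yo} K. Yoshioka, {\it The Betti numbers of the moduli space of stable sheaves of rank 2 on a ruled surface}, Math. Ann. 302 (1995).
\end{thebibliography}
\end{document}
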